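\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tg}{\tilde{\gamma}}
\newcommand{\tA}{\tilde{A}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ev}{ev}

\title[DT invariants for $\ZZ/2$ one-forms]{Donaldson--Thomas invariants for \\ $\ZZ/2$ one-forms on three-manifolds}
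\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The finite-length trajectories of a quadratic differential, weighted by their Donaldson--Thomas invariants, obey the Kontsevich--Soibelman wall-crossing formula.
We show that, in the absence of simple poles, this is the product case of a theorem about three-manifolds.
Consider a two-valued closed one-form which branches along a link and has no other zeros.
We assemble its finite gradient lines, with all of their multiple covers and linking numbers, into an explicit $q$-series, and prove that this series is invariant under deformation of the flow.
On a closed manifold we obtain a superpotential which is well defined up to a change of coordinates.
This proves the analogue, for gradient cycles of rank one, of Joyce's conjecture on counting associative submanifolds.
On a product we recover invariants computed by Haiden and by Kidwai and Williams, and on a twisted interval bundle we find a wall-crossing formula for non-orientable flat surfaces.
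\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gaiotto, Moore, and Neitzke discovered that the saddle connections and ring domains of a quadratic differential $\varphi$ appear and disappear according to the wall-crossing formula of Kontsevich and Soibelman \cite{gmn,ks}.
Bridgeland and Smith explained this by realising $\varphi$ as a stability condition on a 3-Calabi--Yau category \cite{bs}; see also \cite{allegretti}.
The refined Donaldson--Thomas (DT) invariants of such categories were then calculated by Haiden for differentials of finite area \cite{haiden}, and by Kidwai and Williams for those of infinite area \cite{kw}.
A saddle connection between distinct zeros has weight $1$, and a non-degenerate ring domain has weight $q^{1/2}+q^{-1/2}$.
It follows that a product of quantum dilogarithms, one for each trajectory in a sector of phases, does not change as $\varphi$ moves.

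The trajectories of $\varphi$ are the gradient lines of the closed one-form $\re\sqrt{\varphi}$, which is defined up to sign.
Such $\ZZ/2$ one-forms also exist on three-manifolds, where they branch along a link.
They occur in gauge theory \cite{taubes}, in the physics of five-branes on three-manifolds \cite{ccv}, and in Donaldson's adiabatic description of $G_2$-manifolds \cite{donaldson}.
In the last setting, Donaldson and Scaduto model associative submanifolds by \emph{gradient cycles} \cite{ds}.
A gradient line from the link to itself stands for an associative sphere, and a closed gradient line stands for an associative $S^1\times S^2$.
These are the gradient cycles of rank one, by which we mean those labelled by a single vanishing cycle up to sign.

It is natural to ask whether these lines can be counted invariantly.
Joyce has conjectured that associative homology spheres, corrected by linking numbers, define a superpotential which is invariant up to a `quasi-identity' change of coordinates \cite[Section~7]{joyce}.
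Donaldson and Scaduto show that gradient cycles undergo transitions of the expected kinds, but they set multiple covers aside.
The method used for quadratic differentials is not available here, since a general three-manifold has no phases by which to order a product and no evident category.

Two special situations are understood.
When there is no branching, closed orbits are counted by a zeta function \cite{hutchings,hl}.
For fibred knot complements, Park refined this count using linking numbers and proved its invariance by bifurcation analysis \cite{park}; see also \cite{cel}.
When the three-manifold is a product, Ekholm, Longhi, Park, and Shende obtain a wall-crossing element from the holomorphic curve counts of \cite{es}, and evaluate it for a single transverse disc \cite{elps}.

The goal of this paper is to give an explicit count for an arbitrary three-manifold and branch link, with all multiple covers included, and to prove that it is invariant.

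\textbf{Results.}
Let $M$ be a compact oriented three-manifold and let $Y\to M$ be a double cover branched along a one-manifold~$L$.
We consider an anti-invariant closed one-form $\alpha$ on $Y$ with no zeros off~$L$, together with a gradient-like flow $V$ which is standard near~$L$.
We call $V$ a \emph{branched flow} and $\alpha$ a \emph{Lyapunov form} (Definition~\ref{def:flow}).
An \emph{orbit} $\gamma$ is a flow line in $M$ which either joins $L$ to itself or is closed.
Its preimage $\tg\subset Y$ is an oriented closed curve, and its \emph{length} is $\int_{\tg}\alpha$.

Put $v=q^{1/2}$ and write the quantum dilogarithm as
\[
\E(x)=\sum_{d\geqslant0}e_d\,x^d,\qquad e_d=\frac{v^d}{(v^2-1)(v^4-1)\cdots(v^{2d}-1)}.
\]
A line field $W$ transverse to the flow frames the curves $\tg$ and measures how much the flow twists along them.
We use it to attach an explicit weight $c_\gamma(d)$ to each $d$-fold covered orbit.
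For instance, an orbit joining $L$ to itself with twisting number $f$ has weight $(-1)^{fd}v^{fd(d-1)}e_d$.
We then define
\[
\cZ(V,W)=\sum_{(d_\gamma)}\ \prod_\gamma c_\gamma(d_\gamma)\cdot\Bigl[\,\bigsqcup_\gamma\tg^{\,d_\gamma}\Bigr]=\sum_{\beta\in H_1(Y;\ZZ)}\cZ_\beta(V,W)
\]
in the $\mathfrak{gl}_1$ skein module of~$Y$, which records linking numbers as powers of~$v$ (Section~\ref{sect:series}).

\begin{theorem}[Section~\ref{sect:inv}]\label{thm:main}
Let $(V_t,\alpha_t,W_t)$, $0\leqslant t\leqslant1$, be a path of branched flows with Lyapunov forms and framings, and let $\beta\in H_1(Y;\ZZ)$.
Suppose that no orbit of $V_t$ of length at most $\alpha_t(\beta)$ meets $\partial M$.
Then $\cZ_\beta(V_t,W_t)$ is independent of~$t$.
\end{theorem}

Suppose, for example, that the flow is prescribed near $L\cup\partial M$, is tangent to $\partial M$, and has no orbits there.
The flows with a given Lyapunov form then make up a convex set, so $\cZ$ is an invariant of the one-form.
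Changing the framing only rescales its variables.
When $Y$ has integer linking numbers, $\cZ$ factorises into quantum dilogarithms, and the exponents give refined DT invariants $\Omega(\beta)\in\ZZ[q^{\pm1/2}]$ of the one-form (Corollary~\ref{cor:int}).

If $M$ is closed, then the relevant part of the skein module vanishes.
However, Theorem~\ref{thm:main} is proved by local identities, and these have the following consequence, which is of the form predicted by Joyce.

\begin{theorem}[Section~\ref{sect:super}]\label{thm:super}
Let $M$ be closed and $L$ be oriented.
The classical limit of the count defines a superpotential $\Phi(V)$ for every regular branched flow $V$ with a Lyapunov form.
If $V_0$ and $V_1$ agree near $L$ and have a common Lyapunov form, then $\Phi(V_0)$ and $\Phi(V_1)$ differ by a quasi-identity automorphism.
\end{theorem}

A quadratic differential on a surface $X$ and an interval of phases $I$ give a branched flow on $X\times I$, whose slice at height $s$ is the foliation of phase~$s$.
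See Definition~\ref{def:simple} for the meaning of `simple', a condition which generic differentials satisfy.

\begin{theorem}[Section~\ref{sect:qd}]\label{thm:qd}
Let $\varphi$ be a quadratic differential on $X$ with simple zeros and no simple poles, which is simple over~$I$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The series of $X\times I$ is the product, in order of decreasing phase, of a factor $\E(x^\gamma)$ for each saddle connection between distinct zeros and a factor $\E(-vx^\gamma)^{-1}\E(-v^{-1}x^\gamma)^{-1}$ for each ring domain, where $\gamma$ denotes the class.
\item Suppose that $I=[-a,a]$ and that $\iota$ is a free antiholomorphic involution with $\iota^*\varphi=\overline{\varphi}$.
Then the series of the twisted interval bundle over $X/\iota$ is the same product, taken over trajectories modulo~$\iota$, except that each horizontal M\"obius band contributes
\[
(1+\xi)\,\E(-v\xi^2)^{-1},
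\]
where $\xi$ is the class of its core.
\end{enumerate}
\end{theorem}

The factors in (1) are those given by the DT invariants of \cite{haiden,kw}, so Theorem~\ref{thm:main} contains the refined wall-crossing formula for these differentials.
Part (2) gives a wall-crossing formula for non-orientable flat surfaces, of finite or infinite area.

We prove Theorem~\ref{thm:main} by classifying the bifurcations in a generic path of flows and establishing an identity for each, as summarised in Table~\ref{table}.
The weights of closed orbits and the first two identities are those of Park \cite{park}.
The next two are classical, and their interpretation in terms of linked discs is due to Ekholm, Kucharski, and Longhi \cite{ekl}.

The real difficulty is the last case, in which the two ends of one orbit meet.
Orbits of arbitrarily high winding number can then be created and destroyed at the same moment.
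Which ones occur, and how they link, depends on a $2\times2$ matrix, so there are infinitely many identities to prove.
We show that the first coefficient at which such an identity fails is independent of the matrix.
A Dehn twist multiplies this coefficient by $q^{n(n-1)}$ in degree~$n$, which leaves only degree one to be checked.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|l|l|}
\hline
Bifurcation & Event & Identity \\ \hline
Saddle-node & two closed orbits cancel & $(1-x)(1-x)^{-1}=1$ \\ \hline
Period doubling & a closed orbit doubles & $(1-x^2)(1-x)^{-1}=1+x$ \\ \hline
Fold & two connections cancel & $\E(x)\E(x)^{-1}=1$ \\ \hline
Crossing & ends of two connections meet & pentagon identity \\ \hline
Homoclinic & ends of one connection meet & Proposition~\ref{prop:hom} \\ \hline
\end{tabular}
\medskip
\caption{The bifurcations of a branched flow and the corresponding identities.}\label{table}
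\end{table}

Our results concern flows.
We prove nothing about actual associative submanifolds, and we do not treat the trivalent gradient cycles of higher rank.
Simple poles, which would give singular lines with one prong, are not included.
We expect $\cZ$ to be a specialisation of the curve count of \cite{es} for the graph of~$\alpha$, but we neither prove nor use this.

\textbf{Organisation.}
Section~\ref{sect:flows} introduces branched flows and lists their generic bifurcations.
The series is defined in Section~\ref{sect:series}, and Section~\ref{sect:inv} proves its invariance.
We extract the DT invariants and the superpotential in Section~\ref{sect:dt}, before returning to quadratic differentials in Section~\ref{sect:qd}.

\section{Branched flows}\label{sect:flows}

Throughout, $M$ is a compact oriented three-manifold, possibly with boundary and corners, and all objects on $M$ are assumed to extend slightly beyond $\partial M$.
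We fix a double cover $Y\to M$ with involution~$\tau$, branched along a properly embedded one-manifold~$L$.
We identify $L$ with its preimage and give $Y$ the induced orientation.

\subsection{Flows and orbits}

\begin{definition}\label{def:flow}
A \emph{branched flow} is a vector field $V$ on $Y$ with $\tau_*V=-V$ and no zeros off~$L$, such that every point of $L$ lies in a \emph{standard chart}.
This is an oriented chart $(w,s)\in\CC\times\RR$ in which $\tau(w,s)=(-w,s)$ and $V$ is a positive multiple of the gradient of $\re w^3$.
A \emph{Lyapunov form} for $V$ is a closed one-form $\alpha$ on $Y$ with $\tau^*\alpha=-\alpha$ and $\alpha(V)>0$ off~$L$.
\end{definition}

In a path of flows, the standard charts are required to vary smoothly.
Perturbations of a flow will be small and supported away from~$L$, so that they preserve a given Lyapunov form.
We call the images in $M$ of the flow lines \emph{leaves}.

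In a standard chart, write $w^3=u+iy$.
The flow preserves $y$ and $s$ and increases~$u$.
At each point of~$L$, three flow lines depart along the rays $\arg w=0,2\pi/3,4\pi/3$, and three arrive along the opposite rays.
These project to three \emph{prongs} in~$M$.

Any two prongs bound a sector.
After rotating the chart, this sector is $0<\arg w<\pi/3$, where $y>0$.
We call $\arg w=0$ its \emph{departing} prong and $\arg w=\pi/3$ its \emph{arriving} prong.
Their preimages are oriented straight lines in the $w$-plane with directions $1$ and $e^{4\pi i/3}$, so their intersection number is
\begin{equation}\label{eq:sign}
(\text{departing})\cdot(\text{arriving})=-1.
\end{equation}
Note also that $(\overline{w},-s)$ is another standard chart, in which the $(y,s)$-plane is rotated through~$\pi$.

An \emph{orbit} is a leaf contained in $M$ which is either a \emph{connection}, with both ends on~$L$, or a \emph{closed leaf}.
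The preimage $\tg$ of a connection is a smooth oriented circle.
The preimage of a closed leaf consists of two circles, because a $\tau$-invariant closed flow line would contain a fixed point of~$\tau$.
We write $[\gamma]\in H_1(Y;\ZZ)$ for the class of~$\tg$, so that the length of $\gamma$ is $\alpha([\gamma])>0$.

\begin{definition}
A connection is \emph{non-degenerate} if its linearised holonomy does not take the tangent line of $L$ at one end to the tangent line of $L$ at the other.
A closed leaf is \emph{non-degenerate} if no eigenvalue of its linearised return map is a root of unity.
The flow is \emph{regular} if all orbits are non-degenerate and the ends of the connections are pairwise distinct points of~$L$.
\end{definition}

For a regular flow the curves $\tg$ are embedded and pairwise disjoint.
The following example shows that branched flows are plentiful.

\begin{example}
Let $\alpha$ be a closed one-form on~$M$, or a $\ZZ/2$ one-form as above, which is now allowed to have Morse zeros of index $1$ and~$2$.
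Near such a zero it is $\pm\,d\re(\zeta^2/2)$, where $\zeta=r+iz$ in suitable cylindrical coordinates.
Replace it there by
\[
\pm\re\bigl(\sqrt{\zeta^2-a^2}\,d\zeta\bigr)
\]
with $a>0$ small.
This form is smooth across the axis, branches along the circle $\zeta=a$, and has no other zeros.
Its Euclidean gradient is standard along the circle.
Near $|\zeta|=1$ the two forms differ by an exact form of size $O(a^2)$, so they can be patched without creating zeros.
After doing this at each zero, we have a Lyapunov form for a branched flow.
See \cite{chy} for a harmonic version of this surgery.
\end{example}

\subsection{Generic families}

\begin{lemma}\label{lem:compact}
In a convergent sequence of branched flows with Lyapunov forms, the lengths of orbits are bounded away from zero.
A sequence of orbits of bounded length has a subsequence converging either to a cover of a closed leaf, or to a finite chain or cycle of connections in which consecutive terms meet at a point of $L$ along different prongs.
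\end{lemma}

\begin{proof}
Choose neighbourhoods $N'\Subset N$ of~$L$, covered by finitely many standard charts, such that a flow line meeting $N'$ either leaves $N$ or ends on $L$ in each direction.
Outside $N'$ we have $\alpha(V)\geqslant c>0$ uniformly.
This gives the lower bound.
It also bounds the number of visits which an orbit of bounded length pays to~$N'$ from outside~$N$, and the time which it spends outside~$N'$.
The pieces outside $N'$ subconverge by continuous dependence on initial conditions.
The pieces inside $N'$ are level curves of $(y,s)$, which subconverge to a level curve or to the two prongs of a sector.
\end{proof}

To describe the generic bifurcations we need one definition.
In the $(y,s)$-plane, let $\mathbf{e}=(0,1)$ and let $\ell=\RR\mathbf{e}$ be the line $y=0$.
Let $A\in\mathrm{GL}_2^+(\RR)$ have eigenvalues $\lambda_1,\lambda_2$, and put $\lambda_0=1$.
We call $A$ \emph{non-resonant} if
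\begin{equation}\label{eq:nonres}
A^m\ell\neq\ell,\qquad\det(A^m-1)\neq0,\qquad\det\bigl(\lambda_j^{k_i}\bigr)_{0\leqslant i,j\leqslant2}\neq0
\end{equation}
for all integers $m\geqslant1$ and $0=k_0<k_1<k_2$.
The last determinant is non-zero when the $\lambda_j$ are distinct and positive.
Hence the resonant matrices lie in a countable union of proper algebraic subsets.

\begin{proposition}\label{prop:generic}
Regular flows are dense.
A path between regular flows can be perturbed, keeping its ends fixed, so that each $V_{t_0}$ either is regular or fails to be so in exactly one of the following ways.
In each case the degeneracy is unfolded transversally by~$t$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \emph{Saddle-node.} A closed leaf has a simple eigenvalue~$1$, with non-degenerate normal form.
\item \emph{Period doubling.} A closed leaf has a simple eigenvalue~$-1$, with non-degenerate normal form.
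\item \emph{Fold.} The holonomy along a connection takes $L$ to a curve with a quadratic tangency to~$L$.
\item \emph{Crossing.} Two different connections share one endpoint, and the composite of their linearised holonomies does not take the tangent line of $L$ to the tangent line of~$L$.
\item \emph{Homoclinic.} The two ends of a connection coincide.
In the coordinates $z=(y,s)$, the holonomy from the departing prong to the arriving prong is
\[
P_t(z)=Az+(t-t_0)b+O\bigl(|z|^2+|t-t_0|^2\bigr),
\]
where $A$ is non-resonant and $b\notin\RR(A-1)\mathbf{e}$.
\end{enumerate}
For each~$T$, every $V_t$ has finitely many orbits of length at most~$T$, and these are involved in a bifurcation for only finitely many~$t$.
\end{proposition}

\begin{proof}
Distinct orbits have disjoint embedded interiors.
Given finitely many of them, we can therefore change their holonomy germs independently, and in any direction, by perturbing $V$ in small flow boxes.
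It follows that the space of flows with a chosen tuple of distinct orbits is cut out transversally.
On this space, the positions of the ends along $L$ and the remaining jets of the holonomies vary independently.

A tangency, a coincidence of two ends, and an eigenvalue $\pm1$ are then conditions of codimension one.
Two of these at once have codimension two.
So does any other root of unity as an eigenvalue, and so does the failure of any of the further conditions in (1)--(5).
There are countably many conditions in all, and the Sard--Smale theorem gives the first two assertions.
For closed leaves this is the classical argument of \cite{brunovsky}.

By Lemma~\ref{lem:compact}, an orbit of length at most $T$ for $t$ near $t_0$ lies near an orbit or a chain of connections of~$V_{t_0}$.
A non-degenerate orbit continues uniquely, and chains with more than one term, or cycles, occur only in cases (4) and~(5).
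The orbits near each degenerate configuration are described in Lemmas~\ref{lem:closed}, \ref{lem:fold}, \ref{lem:cross}, and~\ref{lem:affine}, using only the local conditions (1)--(5).
Those of bounded length are finite in number, and for $t\neq t_0$ they are non-degenerate with distinct ends.
The last assertion follows by compactness.
\end{proof}

\section{The generating series}\label{sect:series}

Having described the objects to be counted, we now specify where the count takes its values and what the weights are.

\subsection{The skein module}

A \emph{framed link} will mean an oriented link with a normal line field, which need not be orientable.
The skein module $\Sk(Y)$ is the $\QQ(v^{1/2})$-vector space spanned by isotopy classes of framed links in~$Y$, subject to three relations.
\begin{itemize}
\item A positive crossing equals $v$ times its oriented smoothing, and a negative crossing equals $v^{-1}$ times its oriented smoothing.
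\item A right-handed half twist of the framing multiplies a link by $v^{1/2}$.
\item A trivially framed unknot in a ball may be deleted.
\end{itemize}
This space is graded by $H_1(Y;\ZZ)$.
The part of degree $\beta$ is one-dimensional if $\beta$ has zero intersection with $H_2(Y;\ZZ)$, and is zero otherwise \cite{przytycki}.

If $Y=\Sigma\times[0,1]$, then $\Sk(Y)$ has a basis $x^\beta$, represented by crossingless diagrams with the vertical framing.
Placing the left factor above the right makes it the quantum torus
\[
x^\beta x^{\beta'}=v^{\beta\cdot\beta'}x^{\beta+\beta'}.
\]

For a knot $K$ with orientable framing, let $K^d$ denote $d$ parallel copies of~$K$.
Adding $r$ full twists to the framing multiplies $K^d$ by $v^{rd^2}$.
We use this rule with $r\in\frac12\ZZ$ to define $K^d$ for an arbitrary framing, and we apply the construction to each component of a link.
Disjoint essential curves in an annulus or M\"obius band, coherently oriented and framed by the band, represent $K^d$, where $K$ is the core and $d$ is the total winding number.
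For the M\"obius band this holds because a half twist on $d$ strands has $d(d-1)/2$ crossings and gives each strand a half twist.

\subsection{Framings and weights}

A \emph{framing} of $V$ is a $\tau$-invariant line field $W$ on $Y$ which is tangent to $L$ along $L$ and transverse to $V$ elsewhere.
It frames each curve~$\tg$.
A framing can be continued along any path of flows.
Framings always exist near a finite union of orbits, which is all that Theorem~\ref{thm:super} requires.

Let $V$ be regular, and choose one lift of an orbit $\gamma$ to a flow line.
Orient the normal plane so that $V$ followed by this orientation is positive.
As a normal line is carried along by the linearised holonomy, it turns relative to $W$ through a total angle $\pi\rho$, measured in an auxiliary metric.

For a connection we start with the tangent line of~$L$.
Then $\rho\notin\ZZ$ by non-degeneracy, and we define the \emph{twisting number} $f=\lceil\rho\rceil$.
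We call a closed leaf \emph{split} if its eigenvalues are real with $|\lambda_1|<1<|\lambda_2|$.
In this case we start with an eigenline and put $f=\rho\in\ZZ$.
In both cases $f$ is independent of the choices.
In particular, passing to the other lift inverts the holonomy and reverses the normal orientation, and these effects cancel.
For a closed leaf which is not split, we put $\epsilon=1$ if $W$ is orientable along the lift, and $\epsilon=-1$ otherwise.

\begin{definition}\label{def:series}
The weights $c_\gamma(d)$ are given by
\[
\sum_{d\geqslant0}c_\gamma(d)x^d=
\begin{cases}
\sum_d(-1)^{fd}v^{fd(d-1)}e_d\,x^d&\text{for a connection},\\[2pt]
\sum_d(-1)^{fd}v^{fd(d-1)}x^d&\text{for a split closed leaf},\\[2pt]
1-\epsilon x&\text{for any other closed leaf}.
\end{cases}
\]
For a regular flow with a Lyapunov form, we define
\[
\cZ_\beta(V,W)=\sum_{\sum d_\gamma[\gamma]=\beta}\ \prod_\gamma c_\gamma(d_\gamma)\cdot\Bigl[\,\bigsqcup_\gamma\tg^{\,d_\gamma}\Bigr]\in\Sk(Y).
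\]
\end{definition}

The sum is finite, since it only involves orbits of length at most $\alpha(\beta)$.
For a flow which is not regular, we define $\cZ_\beta$ using a small regular perturbation.
Theorem~\ref{thm:main} includes the assertion that the choice of perturbation does not matter.

The equation $\E(v^2x)=(1+vx)\E(x)$ gives
\begin{equation}\label{eq:E}
\E(x)^{-1}=\sum_d(-1)^dv^{d(d-1)}e_d\,x^d,\qquad\E(-vx)=(1-x)\,\E(-v^{-1}x).
\end{equation}
Thus a connection contributes $\E(x)$ if $f=0$ and $\E(x)^{-1}$ if $f=1$.
The basic example is a holonomy which is a shear $(y,s)\mapsto(y+cs,s)$, reached through shears, with $W=\partial_s$.
For $c>0$ the line $\ell$ turns clockwise through less than~$\pi$, so $f=0$.
For $c<0$ we have $f=1$.

\begin{lemma}\label{lem:framing}
Let $W$ and $W'$ be framings which agree near~$L$, and let $\theta\colon Y\to\RR/\ZZ$ be the angle from $W$ to $W'$ divided by~$\pi$.
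Then
\[
\cZ_\beta(V,W')=(-v)^{\frac12\int_\beta d\theta}\,\cZ_\beta(V,W).
\]
\end{lemma}

\begin{proof}
Along either lift of~$\gamma$, the field $W'$ makes $k=\frac12\int_{\tg}d\theta$ half turns relative to~$W$.
Hence $\tg^{\,d}$ is multiplied by $v^{kd^2}$.
If $f$ is defined, then it is replaced by $f-k$, which multiplies $c_\gamma(d)$ by $(-1)^{kd}v^{-kd(d-1)}$.
Otherwise $d\leqslant1$, and $\epsilon$ is multiplied by $(-1)^k$.
In all cases the total factor is $(-v)^{kd}$.
\end{proof}

\section{Invariance under bifurcations}\label{sect:inv}

In this section we prove Theorem~\ref{thm:main} by treating the cases of Proposition~\ref{prop:generic} in turn.

Fix a length bound~$T$ and a bifurcation at $t=0$.
Let $U\subset Y$ be the preimage of a thin neighbourhood of the degenerate orbit or pair of orbits, disjoint from all other orbits of length at most~$T$.
The orbits in $U$ define \emph{local series} in $\Sk(U)$ for small $t>0$ and for small $t<0$.
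The other orbits move by an isotopy and keep their weights.
Adjoining a fixed link outside $U$ is a linear map $\Sk(U)\to\Sk(Y)$, so it suffices to show that the two local series agree up to length~$T$.
By Lemma~\ref{lem:framing}, we may use any convenient framing on~$U$.

\subsection{Closed leaves and folds}

\begin{lemma}[{cf.\ \cite{park}}]\label{lem:closed}
The local series agree at a saddle-node and at a period doubling.
\end{lemma}

\begin{proof}
The closed leaves of bounded length lie in the centre manifold, which is an annulus for a saddle-node and a M\"obius band for a period doubling.
Choose $W$ tangent to this band, and let $x^d$ denote $d$ copies of the preimage of its core.
Split leaves in the band then have $f=0$.

At a saddle-node two leaves appear, exactly one of which is split.
They contribute $(1-x)^{-1}(1-x)=1$.

At a period doubling the core changes between being split, with series $(1-x)^{-1}$, and not being split, with series $1+x$.
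On one side there is also a leaf of winding number two.
It is split precisely when the core is split on the other side.
The required identities are therefore
\[
1+x=(1-x)^{-1}(1-x^2),\qquad(1-x)^{-1}=(1+x)(1-x^2)^{-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:fold}
The local series agree at a fold.
\end{lemma}

\begin{proof}
Along the degenerate connection, choose $W$ to be the transport of the tangent line of~$L$.
The nearby connections correspond to the zeros of a function $as^2+bt+\cdots$ with $ab\neq0$.
On one side there are none.
On the other there are two, at which the derivative has opposite signs.
Their values of $\rho$ are thus small and of opposite signs, so their twisting numbers are $0$ and~$1$.
They are separated by a distance of order $|t|^{1/2}$ in the direction of~$W$, up to an error $O(t)$, so their preimages are parallel framed knots.
By \eqref{eq:E}, they contribute $\E(x)\E(x)^{-1}=1$.
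\end{proof}

\subsection{Crossings}

\begin{lemma}\label{lem:cross}
The local series agree at a crossing.
\end{lemma}

\begin{proof}
At the common endpoint, let $\gamma_1$ use the departing prong of a sector and $\gamma_2$ its arriving prong.
Let $s_1$ and $s_2$ be the heights of these ends, so that $s_1-s_2$ changes sign with~$t$.
Any further orbit in $U$ follows $\gamma_2$, crosses the sector at some $(y,s)$ with $y>0$, and then follows~$\gamma_1$.
The leaves which end on $L$ near the far end of $\gamma_i$ form a curve
\[
s=s_i+m_iy+O(y^2),
\]
and the condition in Proposition~\ref{prop:generic}(4) says that $m_1\neq m_2$.
So there is exactly one further connection if $(s_1-s_2)/(m_2-m_1)>0$, and there is none otherwise.
It is non-degenerate, and its ends differ from those of $\gamma_1$ and~$\gamma_2$.

Suppose that $m_1<m_2$.
Extend the coordinates $(y,s)$ along each $\gamma_i$ and take $W=\partial_s$.
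Since a standard chart at the far end may be rotated through~$\pi$, we can insert any number of half twists in these coordinates.
We do this so that both twisting numbers are zero.

The linearised holonomy of $\gamma_i$ is an element of the universal cover of $\mathrm{GL}_2^+(\RR)$.
The elements with $f=0$ form a bundle with connected fibres over the line of slopes $m_i\in\RR$.
Keeping $m_1<m_2$, we can therefore deform the holonomies to the shears
\[
(y,s)\mapsto(y+s-s_i,\,s),
\]
for which $m_1=-1$ and $m_2=1$.
The description of the orbits in the first paragraph holds throughout the deformation, so both local series are unchanged.

Now $U$ is the product of a surface and an interval, and every leaf lies in a slice.
The third connection exists when $s_1>s_2$.
It lies at height $(s_1+s_2)/2$ and has $f=0$.
Writing $\beta_i=[\gamma_i]$, we have $\beta_1\cdot\beta_2=-1$ by~\eqref{eq:sign}.
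The equality of the two local series is the pentagon identity \cite{fk}
\[
\E(x^{\beta_1})\,\E(x^{\beta_1+\beta_2})\,\E(x^{\beta_2})=\E(x^{\beta_2})\,\E(x^{\beta_1}).
\]

If $m_1>m_2$, we use the inverse shears instead.
All three twisting numbers are then~$1$, and the third connection exists when $s_1<s_2$.
The identity required is the inverse of the one above.
\end{proof}

\subsection{Homoclinic connections}

\subsubsection{The model}

Take the half-plane $\RR\times\{y\leqslant0\}$ and the half-cylinder $\RR/\ZZ\times\{y\geqslant0\}$, both with horizontal coordinate~$u$.
Glue the boundary of the cylinder to the segment $0\leqslant u\leqslant1$, and identify the rest of the boundary of the half-plane by $u\sim1-u$.
The result is a flat surface $S_0$ with a single cone point, of angle $3\pi$.
Let $M_0=S_0\times\RR$ and $Y_0=\Sigma_0\times\RR$, where $\Sigma_0$ is the double cover on which $du$ is single-valued.
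Put $\alpha=du$ and $W=\partial_s$.

An isotopy of the $(y,s)$-plane from the identity to a map $P$ defines a branched flow on~$M_0$.
Its leaves follow the isotopy as $u$ runs from $1/3$ to~$2/3$, and are horizontal elsewhere.
A leaf which reaches $u=1$ goes round again if $y>0$, ends on $L$ if $y=0$, and escapes if $y<0$.
The orbits of winding number $m$ are therefore as follows.
\begin{itemize}
\item Connections correspond to points $z\in\ell$ with $P^m(z)\in\ell$ and $y(P^i(z))>0$ for $0<i<m$.
\item Closed leaves correspond to periodic orbits of $P$ of period $m$ contained in $\{y>0\}$.
\end{itemize}
Such an orbit has length $2m$ and class $m\beta_0$ for a fixed non-zero class~$\beta_0$.
We write $x=x^{\beta_0}$, so that the series $\cZ(P)$ is a power series in~$x$.
A neighbourhood of any homoclinic connection can be identified with a neighbourhood of the loop $y=s=0$ in such a model.

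Let $\tA$ be an element of the universal cover of $\mathrm{GL}_2^+(\RR)$ lying over a non-resonant matrix~$A$.
Choose $b$ with $\det((A-1)\mathbf{e},b)>0$.
We let $\cZ^\pm(\tA)$ be the series of $z\mapsto Az\pm b$, formed using an isotopy through affine maps in the class~$\tA$.

\begin{lemma}\label{lem:affine}
These affine flows are regular, and $\cZ^\pm(\tA)$ do not depend on~$b$.
Up to any given degree, the local series of a homoclinic bifurcation with linear part $\tA$ are $\cZ^+(\tA)$ and $\cZ^-(\tA)$.
\end{lemma}

\begin{proof}
By \eqref{eq:nonres}, the only periodic point of an affine map $P(z)=Az\pm b$ is its fixed point, and $P^m(\ell)$ meets $\ell$ transversally in one point.
Along an orbit $z_i=P^i(z_0)$, the numbers $y(z_i)$ satisfy the linear recurrence with characteristic roots $1,\lambda_1,\lambda_2$.
If three of them vanish, then they all vanish, again by~\eqref{eq:nonres}.
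In that case $z_1-z_0$ and $A(z_1-z_0)$ both lie in~$\ell$, so $z_1=z_0\in\ell$.
This contradicts the choice of~$b$.

Hence no orbit of $P$ lies on $\ell$ at three different times.
It follows that the ends of the connections are distinct.
It also follows that each inequality $y>0$ in the description of the orbits either holds or fails strictly.

Conjugating by dilations and by translations along $\ell$ moves the orbits by an isotopy.
These conjugations act transitively on the possible vectors~$b$, which gives the independence of~$b$.

Finally, consider a family $P_t$ as in Proposition~\ref{prop:generic}(5), with $t_0=0$.
For bounded~$m$, the implicit function theorem shows that $\ell\cap P_t^{-m}(\ell)$ and the fixed set of $P_t^m$ each contain exactly one point near the origin, at a distance $O(t)$.
The rescaled maps $|t|^{-1}P_t(|t|z)$ converge in $C^1$ on compact sets to $Az\pm b$ as $t\to0^{\pm}$.
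The isotopies converge likewise.
By the strictness established above, the orbits for small $t$ are isotopic to those of the affine maps and have the same weights.
\end{proof}

\subsubsection{Rigidity}

\begin{proposition}\label{prop:hom}
For every non-resonant $\tA$ we have $\cZ^+(\tA)=\cZ^-(\tA)$.
Hence the local series agree at a homoclinic bifurcation.
\end{proposition}

\begin{proof}
We use induction on the degree, for all $\tA$ at once.
The constant terms are~$1$.
Let $n\geqslant1$, and suppose that for every non-resonant $\tA$ we have
\[
\cZ^+(\tA)-\cZ^-(\tA)\equiv\delta(\tA)\,x^n\pmod{x^{n+1}}.
\]
We must show that $\delta=0$.

\emph{Step 1: $\delta$ is constant.}
Let $\tA_0$ be any element with $A_0\mathbf{e}\neq\mathbf{e}$, possibly resonant.
Choose a non-resonant $A_\infty$ very close to~$A_0$.
Using a cut-off function, construct a diffeomorphism $P_0$ of the plane which equals $A_0$ near the origin, equals $A_\infty$ outside the unit disc, and has derivative close to $A_0$ everywhere.
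Let $\mathcal{N}$ be a small convex $C^1$-neighbourhood of $P_0$ among the smooth maps equal to $A_\infty$ outside the disc of radius two.
Each $P\in\mathcal{N}$ has an isotopy determined up to homotopy by~$\tA_0$.

The linear map $A_\infty$ has no orbits other than the loop at the origin.
Hence all orbits of winding number at most~$n$, for all $P\in\mathcal{N}$, pass through the disc of radius two and stay in a fixed compact part of~$M_0$.
Proposition~\ref{prop:generic} therefore applies to paths in~$\mathcal{N}$.

For $P\in\mathcal{N}$, the curve $\{P(z)-z:z\in\ell\}$ is a graph over the line $\RR(A_0-1)\mathbf{e}$.
Let $b$ be the positive unit normal to this line, and let $\nu(P)b$ be the point of the graph above the origin.
Then $P$ has a homoclinic connection of winding number one if and only if $\nu(P)=0$.
Let $\chi$ be a bump function which equals $1$ near the origin.
For $P$ near $P_0$ and $t$ small, we have $\nu(P+t\chi b)=\nu(P)+t$.
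So two maps near $P_0$ with $\nu>0$ can be joined within $\mathcal{N}\cap\{\nu>0\}$: take the segment between them and correct it by multiples of~$\chi b$.

A generic such path meets bifurcations of the first four kinds, and homoclinic connections of winding number $m\geqslant2$.
The former preserve the series, by Lemmas~\ref{lem:closed}, \ref{lem:fold}, and~\ref{lem:cross}.
For the latter, only the terms of the local series of degree at most $n/m<n$ are relevant modulo $x^{n+1}$.
These terms agree, by Lemma~\ref{lem:affine} and the inductive hypothesis.
Thus, modulo $x^{n+1}$, the series takes a single value $F_+$ on the regular maps near $P_0$ with $\nu>0$.
Similarly it takes a single value $F_-$ on those with $\nu<0$.

Now let $\tA$ be non-resonant and close to~$\tA_0$.
Choose $P$ near $P_0$ which equals $A$ near the origin.
Every other orbit of winding number at most $n$ leaves the region where $P=A$, so we can arrange that these orbits are non-degenerate with distinct ends.
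The family $P+t\chi b$ then has a homoclinic bifurcation with linear part~$\tA$.
Its local series first differ in degree~$n$, so the other orbits do not contribute to the jump modulo $x^{n+1}$.
We obtain
\[
F_+-F_-=\delta(\tA)\,x^n.
\]

Hence $\delta$ is constant on the non-resonant elements near~$\tA_0$.
The condition $A_0\mathbf{e}=\mathbf{e}$ defines a submanifold of codimension two, whose complement is connected.
The non-resonant elements are dense in this complement, so $\delta$ is constant.

\emph{Step 2: the case $n\geqslant2$.}
Let $h$ be the diffeomorphism of $M_0$ which rotates the $(y,s)$-plane through an angle increasing from $0$ to $2\pi$ as $u$ runs from $1/3$ to~$2/3$, and is the identity elsewhere.
It takes the two affine flows of $\tA$ to the corresponding flows of another lift $\tA'$ of the same matrix~$A$.

The link $x^n$ has $n$ strands in each of the two lifts of the twisting region, so $h_*x^n=v^{2n^2}x^n$.
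The definition of the series is natural, so $\cZ(h_*V,h_*W)=h_*\cZ(V,W)$.
On the other hand, $h_*W$ makes two half turns relative to $W$ in each winding.
By Lemma~\ref{lem:framing}, replacing $h_*W$ by $W$ multiplies the coefficient of $x^n$ by $v^{-2n}$.
Therefore
\[
\delta(\tA')=v^{2n(n-1)}\,\delta(\tA).
\]
Since $\delta$ is constant and $n\geqslant2$, it is zero.

\emph{Step 3: the case $n=1$.}
By Step~1, it suffices to treat one matrix.
Take the shear $(y,s)\mapsto(y+s,s)$ followed by the shear $(y,s)\mapsto(y,s+y-\mu)$, so that
\[
P(y,s)=(y+s,\ y+2s-\mu).
\]
The linear part has positive entries and distinct positive eigenvalues different from~$1$, so it is non-resonant.
The two sides of the bifurcation are $\mu>0$ and $\mu<0$.

The connection of winding number one departs at height~$0$, arrives at height~$-\mu$, and has $f=0$.
The projection of its preimage to $\Sigma_0$ has one crossing, at the branch point.
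By \eqref{eq:sign}, this crossing is negative if $\mu>0$ and positive if $\mu<0$.
The fixed point $(\mu,0)$ gives a closed leaf only if $\mu>0$.
This leaf is split, and it has $f=0$ because the expanding eigenline stays in the positive quadrant.

The coefficient of $x$ is therefore $e_1v^{-1}+1$ for $\mu>0$ and $e_1v$ for $\mu<0$.
These are equal, since $e_1=(v-v^{-1})^{-1}$.
\end{proof}

\begin{remark}
In the example of Step~3, degree two can also be checked by hand.
For $\mu<0$ the only contribution is the double cover of the connection.
For $\mu>0$ there are in addition a connection of winding number two with three negative crossings, the union of the first connection with the closed leaf, and the double cover of the closed leaf.
Indeed,
\[
e_2v^4=e_2v^{-4}+e_1v^{-3}+e_1v^{-1}+1.
\]
\end{remark}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:compact}, the hypothesis on $\partial M$ is preserved by small perturbations.
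Suppose first that $V_0$ and $V_1$ are regular, and make the path generic as in Proposition~\ref{prop:generic}.
The orbits contributing to $\cZ_\beta$ have length at most $\alpha_t(\beta)$, so they never meet $\partial M$.

Away from finitely many times, these orbits move by an isotopy of framed links.
Their weights are constant, since a twisting number can jump only at a degenerate connection, and a closed leaf can cease to be split only at an eigenvalue~$\pm1$.
At the remaining times, $\cZ_\beta$ is unchanged by Lemmas~\ref{lem:closed}, \ref{lem:fold}, and~\ref{lem:cross} and Proposition~\ref{prop:hom}.

Applying this to short paths shows that $\cZ_\beta$ is well defined for flows which are not regular.
The general case follows.
\end{proof}

\section{Donaldson--Thomas invariants and the superpotential}\label{sect:dt}

We now turn the series into numerical invariants.
Given a power series $F=\sum_da_d\,x^d$ in finitely many variables and a symmetric matrix~$C$, we call $\sum_dv^{d\cdot Cd}a_d\,x^d$ the \emph{twist} of $F$ by~$C$.

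\subsection{Integrality}

Suppose that $Y$ is embedded in an oriented integral homology sphere.
Sending a framed link of class $\beta$ and total self-linking number $k$ to $v^kx^\beta$ defines a linear map $\ev$ from $\Sk(Y)$ to the commutative group algebra of $H_1(Y;\ZZ)$.
The curves $\tg$ have a linking matrix $C$ with integer entries; for a closed leaf, the two lifts have framings which are either both integral or both half-integral.
The series $\ev\cZ$ is obtained by twisting
\begin{equation}\label{eq:untwisted}
\prod_\gamma\ \sum_{d\geqslant0}c_\gamma(d)\,x_\gamma^d
\end{equation}
by $C$ and then putting $x_\gamma=x^{[\gamma]}$.
The part coming from connections thus has the form of the DT generating series of a symmetric quiver, with a vertex for each connection.

\begin{corollary}\label{cor:int}
There are unique integers $\Omega_k(\beta)$, with only finitely many non-zero for each~$\beta$, such that
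\[
\ev\cZ(V,W)=\prod_{\alpha(\beta)>0}\ \prod_{k\in\ZZ}\E\bigl((-v)^kx^\beta\bigr)^{(-1)^k\Omega_k(\beta)}.
\]
The refined DT invariant $\Omega(\beta)=\sum_k\Omega_k(\beta)q^{k/2}$ is constant along any path as in Theorem~\ref{thm:main}.
\end{corollary}

This is the normalisation of \cite[Definition~4.10]{kw}.

\begin{proof}
Call a power series \emph{admissible} if it is a product of integer powers of the series $\E((-v)^kx^d)$, with finitely many $k$ for each $d\neq0$.
Kontsevich and Soibelman prove that twisting by a symmetric integer matrix preserves admissibility \cite[Section~6.1, Theorem~9]{ks_coha}; their $q^{1/2}$ is our~$-v$.

By \eqref{eq:E}, the series $1-x$ is admissible.
The factor of \eqref{eq:untwisted} belonging to a connection is the twist by $f$ of $\E((-v)^{-f}x)$, and that of a split leaf is the twist by $f$ of $(1-(-v)^{-f}x)^{-1}$.
Finally, $1+x$ is the twist by $1$ of $1-(-v)^{-1}x$.
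So \eqref{eq:untwisted} and its twist by $C$ are admissible.

Only finitely many monomials in the $x_\gamma$ specialise to a given~$x^\beta$, which gives the factorisation.
The exponents are determined by induction on $\alpha(\beta)$, and their invariance follows from Theorem~\ref{thm:main}.
\end{proof}

\subsection{Closed manifolds}\label{sect:super}

Now let $M$ be closed and orient~$L$.
Put $H=H_1(Y;\ZZ)/\text{torsion}$.
Fix a finite set $\mathcal{A}$ of Lyapunov forms common to the flows under consideration, and measure length using one of them, say~$\alpha$.
Let $\mathfrak{m}$ be the set of series $\sum a_\beta x^\beta$ with rational coefficients, supported on classes on which all forms in $\mathcal{A}$ are positive, and having finitely many terms of length below any bound.
A \emph{quasi-identity automorphism} of $\QQ\oplus\mathfrak{m}$ is a continuous automorphism
\[
x^\beta\mapsto g(\beta)\,x^\beta,
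\]
where $g\colon H\to1+\mathfrak{m}$ is a homomorphism.
One may take $\mathcal{A}=\{\alpha\}$.
A larger set allows fewer automorphisms, and so gives a finer invariant.

Let $V$ be regular.
Choose disjoint framed links $K_1,\dots,K_r$ which represent a basis of $H$ and avoid the orbits, and write $[\gamma]=\sum_in_i(\gamma)[K_i]$.
Near each orbit choose a framing given by a $\tau$-invariant vector field, which points positively along $L$ at the ends.
This determines the weights~$c_\gamma$.
The framed cycles $\tg-\sum_in_i(\gamma)K_i$ are rationally null-homologous, so they have a rational linking matrix~$C$.

Let $F_C$ be the twist of \eqref{eq:untwisted} by~$C$, and put $v=e^\hbar$.
We define the \emph{superpotential} by
\[
\Phi_C=\lim_{\hbar\to0}2\hbar\log F_C,\qquad\Phi(V)=\Phi_C\big|_{x_\gamma=x^{[\gamma]}}.
\]
An unlinked connection with $f=0$ contributes $-\mathrm{Li}_2(-x^{[\gamma]})$.
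The next lemma determines the corrections due to linking.

\begin{lemma}\label{lem:hj}
The limit $\Phi_C$ exists.
If $C$ varies linearly in a parameter~$t$, and $D_\gamma=x_\gamma\,\partial/\partial x_\gamma$, then
\[
\partial_t\Phi_C=\tfrac12\sum_{\gamma,\gamma'}\dot C_{\gamma\gamma'}\,D_\gamma\Phi_C\,D_{\gamma'}\Phi_C.
\]
\end{lemma}

\begin{proof}
We have $\partial_tF_C=\hbar\sum\dot C_{\gamma\gamma'}D_\gamma D_{\gamma'}F_C$.
Hence $G=2\hbar\log F_C$ satisfies
\[
\partial_tG=\sum_{\gamma,\gamma'}\dot C_{\gamma\gamma'}\bigl(\tfrac12D_\gamma G\,D_{\gamma'}G+\hbar\,D_\gamma D_{\gamma'}G\bigr).
\]
By induction on the degree, if $G$ is regular at $\hbar=0$ for one value of~$C$, then it is regular for all values.
Take $C$ to be diagonal, with entries $-f$ wherever $f$ is defined and $0$ elsewhere.
Then $F_C$ is a product of rescaled series $\E(x)$ and $(1-x)^{\pm1}$.
Regularity follows from
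\[
\log\E(x)=\sum_{k\geqslant1}\frac{(-1)^{k-1}x^k}{k(v^k-v^{-k})}.
\]
Setting $\hbar=0$ in the equation for $G$ gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
As in Lemma~\ref{lem:framing}, changing the vector field near an orbit multiplies $x_\gamma$ by an even power of~$v$.
This has no effect on~$\Phi$.

Join $V_0$ to $V_1$ by a segment, and perturb it as in Proposition~\ref{prop:generic}.
We may also assume that the orbits cross the links $K_i$ transversally, one at a time, and only when the flow is regular.

A bifurcation then takes place in a neighbourhood $U$ disjoint from the~$K_i$.
We frame all orbits in $U$ by a single vector field.
Assigning to a link the power of $v$ given by its corrected self-linking number respects the skein relations in the complement of the~$K_i$.
So the local identities of Section~\ref{sect:inv} show that the specialisation of~$F_C$, and hence~$\Phi$, is unchanged.

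When a strand of $\tg_0$ crosses~$K_i$, the entry $C_{\gamma\gamma'}$ changes by
\[
\pm\bigl(\delta_{\gamma\gamma_0}\,n_i(\gamma')+n_i(\gamma)\,\delta_{\gamma'\gamma_0}\bigr).
\]
Interpolate linearly between the two matrices, apply Lemma~\ref{lem:hj}, and put $x_\gamma=x^{[\gamma]}$.
We obtain
\[
\partial_t\Phi=p_t\,\partial_i\Phi.
\]
Here $\partial_i$ is the derivation $x^\beta\mapsto n_i(\beta)x^\beta$, and $p_t\in\mathfrak{m}$ is the specialisation of $\pm D_{\gamma_0}\Phi_C$.
The time-dependent derivation $p_t\partial_i$ integrates, order by order, to a quasi-identity automorphism which takes the old superpotential to the new one.

This automorphism is trivial modulo terms whose length is at least that of~$\gamma_0$.
For each length bound there are only finitely many crossings, so the ordered composite of all these automorphisms converges.
It takes $\Phi(V_0)$ to $\Phi(V_1)$.

Finally, a different choice of the $K_i$ changes $C_{\gamma\gamma'}$ by $\sum_i\bigl(a_i(\gamma)n_i(\gamma')+n_i(\gamma)a_i(\gamma')\bigr)$ for some rational numbers $a_i(\gamma)$.
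The same calculation shows that this also changes $\Phi$ by a quasi-identity automorphism.
\end{proof}

\section{Wall-crossing for quadratic differentials}\label{sect:qd}

In this section we evaluate the series for flows coming from flat surfaces, and so prove Theorem~\ref{thm:qd}.

\subsection{The flow of a sector}

Let $\varphi$ be a quadratic differential on a compact Riemann surface~$X$.
We assume that it has at least one zero, that its zeros are simple, and that it has no simple poles.
Let $I$ be a closed interval of length less than~$1$, with midpoint~$s_0$, and suppose that no degenerate ring domain has phase in~$I$.

Remove small discs around the poles to obtain a surface~$X'$.
By the local structure of the foliation at a pole \cite[Section~7]{strebel}, we can do this so that every saddle connection and closed geodesic with phase in $I$ lies in the interior of~$X'$.
Let $\Sigma\to X'$ be the spectral cover, and let $\lambda=\sqrt{\varphi}$.

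We take $M=X'\times I$ and $Y=\Sigma\times I$.
On the slice at height~$s$, let $V$ be the direction in which $e^{-i\pi s}\lambda$ is positive.
This is a branched flow, with standard charts given by $w^3=e^{-i\pi s}\int\lambda$.
It has Lyapunov form $\re(e^{-i\pi s_0}\lambda)$ and framing $W=\partial_s$.
Its orbits at height $s$ are the saddle connections and closed geodesics of phase~$s$.
This is the flow meant in Theorem~\ref{thm:qd}(1).

Suppose next that $I=[-a,a]$ and that $\iota$ is a free antiholomorphic involution with $\iota^*\varphi=\overline{\varphi}$.
Choose $X'$ to be invariant, and lift $\iota$ to $\Sigma$ so that $\iota^*\lambda=\overline{\lambda}$.
The involution $(\iota,s\mapsto-s)$ acts freely and preserves the orientation, the flow, the Lyapunov form, and the line field~$W$.
The quotient is the twisted interval bundle of Theorem~\ref{thm:qd}(2).
Attaching a collar along $\Sigma\times\{a\}$ makes its skein module a module over the quantum torus of~$\Sigma$.

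\begin{definition}\label{def:simple}
We say that $\varphi$ is \emph{simple over~$I$} if the following conditions hold.
\begin{enumerate}
\item No degenerate ring domain has phase in~$I$, and no saddle connection has phase in $\partial I$.
\item For each $s\in I$, every component of the union of the saddle connections of phase $s$ is either a single saddle connection between distinct zeros, or an embedded circle which consists of one or two saddle connections and is a boundary of a ring domain.
\end{enumerate}
\end{definition}

The second condition holds for generic differentials, by \cite[Proposition~6.1]{kw} in infinite area and \cite[Proposition~5.4]{haiden} in finite area.

\subsection{Ring domains}

An isolated saddle connection is a non-degenerate connection whose holonomy is a positive shear, so it contributes $\E(x^\gamma)$.
A ring domain is a degenerate family of orbits, and has to be perturbed.

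Let $R$ be a ring domain of a simple differential, and shift $s$ so that it lies at height~$0$.
Take flat coordinates $(u,y)$ on it, with $u$ periodic and $0\leqslant y\leqslant h$.
Let $b(u)\geqslant0$ be a function which vanishes near the $u$-coordinates of the zeros on $\partial R$, but does not vanish identically on any boundary saddle connection.
For small $\eta>0$, we perturb the leaves to
\begin{equation}\label{eq:drift}
\frac{dy}{du}=\tan\pi s,\qquad\frac{ds}{du}=\eta\,b(u)\Bigl(\frac h2-y\Bigr),
\end{equation}
cutting off the perturbation outside a small neighbourhood of $\overline{R}\times\{0\}$.

\begin{lemma}\label{lem:ring}
Fix a length bound and let $\eta$ be sufficiently small.
The orbits near $\overline{R}$ within this bound are a closed leaf at $y=h/2$, which is not split, and one connection with $f=0$ near each boundary saddle connection.
At every zero on $\partial R$, the projection of their preimages to $\Sigma$ has a positive crossing.
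\end{lemma}

\begin{proof}
By Lemma~\ref{lem:compact}, the coordinate $y$ is nearly constant along each such orbit.
Away from $y=h/2$, the coordinate $s$ is monotone and non-constant, so there are no closed leaves there.
On a closed leaf $s$ vanishes somewhere, and hence $s=O(\eta)$.
In the coordinates $(y-h/2,\,\eta^{-1/2}s)$, the return map is
\[
\mathrm{id}+\eta^{1/2}\begin{pmatrix}0&c_1\\-c_2&0\end{pmatrix}+O(\eta)
\]
in $C^1$, with $c_1,c_2>0$.
So the origin is its only periodic point of bounded period, and its eigenvalues there are not real.

Each boundary saddle connection is non-degenerate, so it persists with $f=0$.
Near $y=0$, the function $y(u)$ is convex along leaves.
A leaf which starts on $L$ and passes the next zero with $y>0$ therefore has increasing $y$ from then on, and cannot end on $L$ within the length bound.
Thus there are no other connections near this boundary.

Along each persisting connection, $y$ is convex, non-constant, and zero at both ends.
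Hence the connection departs with $s<0$ and arrives with $s>0$.
At each zero the arriving strand lies above the departing strand, so the crossing is positive by~\eqref{eq:sign}.
The substitution $(u,y)\mapsto(-u,h-y)$ preserves the orientation and the form of~\eqref{eq:drift}, which gives the same result for the other boundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qd}]
Only finitely many phases contribute to a given class.
We perturb the corresponding ring domains in disjoint neighbourhoods, and then make the flow regular without affecting the orbits within the length bound.
The series is the product of the local contributions, ordered by height.

(1) Let $x$ be the monomial of a ring domain.
By Lemma~\ref{lem:ring} and~\eqref{eq:E}, a boundary consisting of one saddle connection contributes
\[
\sum_dv^{d^2}e_d\,x^d=\E(-vx)^{-1}.
\]
A boundary consisting of two saddle connections, with commuting monomials $x_1$ and $x_2$ such that $x_1x_2=x$, contributes
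\[
\sum_{d_1,d_2}v^{2d_1d_2}e_{d_1}e_{d_2}\,x_1^{d_1}x_2^{d_2}=\E(x_1)\,\E(x_2)\,\E(-vx)^{-1}.
\]
This last identity is the generating series of the quiver consisting of a two-cycle \cite[Proposition~4.12]{kw}.
The closed leaf contributes $1-x$.
Apart from the factors belonging to saddle connections between distinct zeros, the ring domain therefore contributes
\[
(1-x)\,\E(-vx)^{-2}=\E(-vx)^{-1}\,\E(-v^{-1}x)^{-1}.
\]

(2) No component of the union of the horizontal saddle connections is invariant under~$\iota$.
Indeed, an invariant arc would contain a fixed point.
For an invariant circle, $\iota$ would preserve the side on which the angles are~$\pi$, so it would reverse the circle and again have a fixed point.
Configurations which $\iota$ exchanges in pairs descend to a single copy, and contribute as in~(1).

It remains to treat an invariant ring domain.
Here $\iota$ exchanges the two boundaries and acts as a glide reflection, so the quotient is a M\"obius band.
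If $b$ is chosen to be invariant, then \eqref{eq:drift} descends to the quotient.
The closed leaf becomes the core of the band.
It is not split, since its double is not, and $W$ is not orientable along it.
So it contributes $1+\xi$, where $\xi^d$ denotes $d$ copies of the preimage of the core.
There is now a single boundary, and the curve parallel to it represents~$\xi^2$.
The total is $(1+\xi)\,\E(-v\xi^2)^{-1}$.
\end{proof}

Combining Theorems~\ref{thm:main} and~\ref{thm:qd} gives the wall-crossing formulas.

\begin{corollary}
Let $\varphi_t$ be a path of differentials of fixed polar type, with simple zeros, no simple poles, and no degenerate ring domain of phase in~$I$.
Suppose that $\varphi_0$ and $\varphi_1$ are simple over~$I$.
Let $\beta$ be a class such that no $\varphi_t$ has a saddle connection of length at most $\alpha_t(\beta)$ with phase in $\partial I$.
Then the products of Theorem~\ref{thm:qd}\textup{(1)} for $\varphi_0$ and $\varphi_1$ agree in degree~$\beta$.
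If the path consists of differentials with involutions as in Theorem~\ref{thm:qd}\textup{(2)}, then the same holds for the products described there.
\end{corollary}

\begin{proof}
Trivialise the family of spectral covers, together with the involutions if they are present, to obtain a path of branched flows on a fixed manifold.
A ring domain has a saddle connection in its boundary which is no longer than its closed geodesics.
So the hypothesis of Theorem~\ref{thm:main} is satisfied.
\end{proof}

\begin{remark}
The closed geodesics of a degenerate ring domain reach $\partial M$, so its contribution depends on how the flow is perturbed there.
If the drift $ds/du$ is positive all the way to the boundary, then the calculation above gives $\E(-vx)^{-1}$, that is, $\Omega=q^{1/2}$.
If the drift changes sign once, then there is also a closed leaf, and we obtain $\E(-v^{-1}x)^{-1}$, that is, $\Omega=q^{-1/2}$.
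These are the two values found in \cite[Section~7.2]{kw}, for the uncompleted and completed Jacobian algebras respectively.
In three dimensions, the choice between them is a boundary condition at the double pole.
\end{remark}

\end{document}
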